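\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\kk}{\Bbbk}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Algebraic degeneracy in degree $n+O(\sqrt n\,\log n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
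We prove that on a generic hypersurface $X\subset\PP^{n+1}$ of dimension $n\ge2$ and of degree $d\ge n+C\sqrt n\log n$, where $C$ is an absolute constant, the nonconstant entire curves cover exactly the union $Y\subsetneqq X$ of the rational normal curves of degree at most $(n-3)/(d-n-2)$, and that the big Picard theorem holds modulo $Y$. If moreover $2d\ge3n+2$, the Kobayashi pseudodistance vanishes only along the lines of $X$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A conjecture of Green and Griffiths \cite{GG}, dating from 1979, predicts that on a projective variety of general type, a single proper algebraic subset $Y$ contains the images of all nonconstant holomorphic maps from $\C$. For a smooth hypersurface $X\subset\PP^{n+1}$ of degree $d$, being of general type means that $d\ge n+3$.

Surfaces with $c_1^2>c_2$ were treated by McQuillan \cite{McQ}, and all surfaces of general type in the recent preprint \cite{GHX2}. In arbitrary dimension, Diverio, Merker and Rousseau \cite{DMR} carried out a strategy of Siu ({\em see} \cite{Siu}) and proved the conjecture for generic hypersurfaces of degree $d\ge2^{n^5}$. Here and below, {\em generic} means that the equation lies in a nonempty Zariski open set. After several improvements, among them \cite{Dem,Dar}, B\'erczi and Kirwan \cite{BK} reached the polynomial bound $16n^3(5n+4)$; {\em see} also \cite{Cad}. For hyperbolicity in high degree we refer to \cite{Siu,Bro,RY}.

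Very recently, Guo, Hou and Xie \cite{GHX1} showed that for large $n$, Lebesgue-almost every hypersurface of degree $d\ge2n$ is hyperbolic. They ask in \cite[\S1.8]{GHX1} whether this holds on a Zariski open set, and whether entire curves are degenerate in lower degrees, where $X$ contains lines. We answer the first question for large $n$, and the second one for all but $O(\sqrt n\log n)$ values of $d$.

\begin{theorem}\label{main}
There is an absolute, effectively computable constant $C$ with the following property. Let $X\subset\PP^{n+1}$ be a generic hypersurface of dimension $n\ge2$ and of degree
\[
d\ge n+C\sqrt n\,\log n .
\]
Let $Y$ be the union of the rational normal curves of degree at most $\frac{n-3}{d-n-2}$ contained in $X$. Then $Y$ is a closed algebraic subset of dimension at most $2n-d$, and:
\begin{itemize}
\item[{\bf (i)}] the image of every nonconstant entire curve $\C\to X$ lies in $Y$;
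\item[{\bf (ii)}] every holomorphic map from the punctured disc to $X$ whose image does not lie in $Y$ extends across the puncture.
\end{itemize}
\end{theorem}

Lines and smooth conics count as rational normal curves. Since $Y$ is covered by entire curves, no smaller set satisfies {\bf (i)}. Since lines cover $X$ when $d\le n+1$, the leading term of the degree bound is optimal.

The proof has three parts. The first is a construction of jet differentials. Instead of Riemann-Roch or Morse inequalities, we count linear conditions, as one does for the auxiliary polynomial in Roth's theorem \cite{Roth}. The harmonic series which makes the count succeed is the one found in \cite{GG} and in Demailly's probabilistic estimate \cite{Dem}.

The second part uses the variation of the equation of $X$, an idea which goes back to Clemens, Ein and Voisin \cite{Cle,Ein,Voi} and, for jets, to Siu. We construct no slanted vector fields. We estimate the leading term of a jet differential by means of Harder-Narasimhan filtrations, in the manner of Faltings and W\"ustholz \cite{FW}. Degrees are measured by limits of characteristic functions, as in \cite{McQ} and in the theory of globally valued fields \cite{BDHS}. The outcome is a space of linear forms on polynomials which has small height and contains the evaluation along the curve. The idea of bounding the height of such a space from both sides comes from \cite{GHX1}.

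The third part shows that such a space forces the entire curve to lie on a slowly moving algebraic curve of low degree. This extends the construction of lines in \cite{Voi,CR}, and uses the theorems of Macaulay and Gotzmann in the spirit of \cite{BGM}. The linear span of the moving curve supplies better coordinates. Repeating the argument in these coordinates, we find a curve which moves so slowly that it lies in $X$.

When lines are the only curves which occur, we obtain more.

\begin{theorem}\label{lines}
Let $X\subset\PP^{n+1}$ be generic of degree $d\ge n+C\sqrt n\log n$, and suppose that $2d\ge3n+2$. Then every nonconstant entire curve in $X$ lies in a line, and two distinct points are at Kobayashi pseudodistance zero if and only if a line of $X$ joins them. In particular, for large $n$, a generic hypersurface of degree $d\ge2n$ is Kobayashi hyperbolic.
\end{theorem}

In nearly the same range, Coskun and Riedl \cite{CR} proved that a very general hypersurface is algebraically hyperbolic outside its lines.

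We fall short of the expected statement in two respects. The degrees $n+3\le d<n+C\sqrt n\log n$ are not covered: our estimates lose $d\log d/\log k$ with jets of order $k$, and they also lose the degree of the polynomials needed to separate these jets. And for $2d<3n+2$, we determine $Y$ but do not prove that each entire curve stays in a single rational curve. We have not tried to optimize $C$.

\section{Preliminaries}

\subsection{Curves of low degree}

\begin{lemma}\label{low}
Let $X\subset\PP^{n+1}$ be generic of degree $d\ge n+3$. Every irreducible curve in $X$ of degree $e\le(d-n-2)/3$ is a rational normal curve, and $e(d-n-2)\le n-3$. The union of these curves is closed, of dimension at most $2n-d$.
\end{lemma}

\begin{proof}
Consider an irreducible curve of degree $e$ which spans a $\PP^s$ with $s<e$. It projects birationally onto a plane curve of degree $e$, so it imposes at least $ed-e^2$ conditions on forms of degree $d$. Inside $\PP^s$ it is determined by this plane curve and by $s-2$ sections of a line bundle of degree $e$ on the normalization. This makes at most $e(e+3)/2+(e-3)(e+1)\le2e^2$ parameters, and the span adds at most $e(n+1)$. As $e(n+1)+2e^2<ed-e^2$, there is no such curve in $X$.

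The remaining curves are rational normal. They depend on $(e+1)(n+2)-4$ parameters and impose $ed+1$ conditions, so those in $X$ form a family of dimension at most $n-3-e(d-n-2)$. The union is closed because Chow varieties are projective.
\end{proof}

Under the hypothesis of Theorem~\ref{main} we have $(d-n-2)^2\ge3n$, so this union is $Y$.

\subsection{Heights}\label{heights}
Let $S_j$ be the space of forms of degree $j$ in $X_0,\dots,X_N$. Suppose given a Zariski dense subset $\mathcal S\subset S_d$ and, for each $\varphi\in\mathcal S$, a holomorphic map
\[
f_\varphi\colon\{|z|>1\}\longrightarrow\{\varphi=0\}\subset\PP^N
\]
which does not extend to $z=\infty$. Its characteristic function, computed on the annuli $2\le|z|\le R$, then satisfies $\log R=o(T_{f_\varphi}(R))$. The first main theorem and the lemma on the logarithmic derivative \cite{NW} hold on these annuli with an additional error $O(\log R)$.

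Fix an ultrafilter on $\mathcal S$ containing the traces of all nonempty Zariski open sets, and an ultrafilter on $(2,\infty)$ containing the complements of all sets of finite measure. With respect to the first one, form the ultrapower of the field of meromorphic functions on $\{|z|>1\}$. It carries the derivation $D=\dd/\dd z$. Its field of {\em constants} $\kk$ is the ultrapower of $\C$, and is algebraically closed. The families $(\varphi)$ and $(f_\varphi)$ define a form $F\in S_d\otimes\kk$ and a point $x$ with $F(x)=0$. By construction, {\em the coefficients of $F$ are algebraically independent over $\C$}.

Let $K$ be the differential subfield generated by $\kk$ and the affine coordinates of $x$. Let $\overline x$ be the Zariski closure of $x$ over $\kk$, and $H(j)$ its Hilbert function. Thus $H(j)$ is the dimension over $\kk$ of the span of the monomials of degree $j$ in the coordinates of $x$.

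Let $\overline M$ be a complex projective manifold with an embedding $\C(\overline M)\subset K$. Its tautological $K$-point is represented by holomorphic curves $p_\varphi$. For a line bundle $L$ on $\overline M$ we set
\[
\deg L=\lim_\varphi\,\lim_R\ T_{p_\varphi,L}(R)\big/T_{f_\varphi}(R).
\]
This is finite, because differentiation at most doubles a characteristic function up to negligible terms. It is additive, compatible with pull-backs, and nonnegative on effective divisors. Hence it is the intersection with a movable curve class.

A {\em model} is the complement $M$, in such an $\overline M$, of an effective divisor of degree zero. Two models are dominated by a third one, every $K$-point of a projective variety extends to a morphism from a model, and every constant is a regular function on a model. The {\em height} of $g\in\PP^m(K)$ is $h(g)=\deg g^*\cO(1)$. On a model where $g$ is a morphism,
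\begin{equation}\label{product}
h(g)=\sum_v\deg(v)\,\log\|g\|_v,\qquad \|g\|_v=\max_i\ee^{-\ord_v g_i},
\end{equation}
where $v$ runs over the prime divisors. The height of a polynomial is that of its vector of coefficients. We have $h(x)=1$, so $\dim\overline x\ge1$.

The next lemma is a form of McQuillan's tautological inequality.

\begin{lemma}\label{taut}
For every model $M$ there is a model $M'\to M$ such that $D$ sends the regular functions on any open subset of $M$ to regular functions on its preimage.
\end{lemma}

\begin{proof}
The curves $(p_\varphi,p'_\varphi)$ define a $K$-point of the projective completion of $T_{\overline M}$. They do not meet the divisor at infinity. Their proximity function to it is the mean of $\log^+\|p'_\varphi\|$, which is $O(\log^+T_{p_\varphi}(R)+\log R)$ outside a set of finite measure. So this divisor pulls back to a divisor of degree zero, which we remove.
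\end{proof}

\subsection{Slopes}
A {\em bundle} is a $K$-vector space identified with the fiber, at the tautological point, of a vector bundle on a model. We pass freely to higher models. Every subspace then becomes a subbundle, so subspaces and quotients are bundles. The degree of a bundle is that of any extension of its determinant to $\overline M$. A linear map is {\em regular} if it is a morphism of vector bundles on some model.

We regard $K^m$ as a trivial bundle, and likewise $S_j$ and $S_j^*$, with scalars extended to $K$. For a subspace $W$ of a trivial bundle, $h(W):=-\deg W\ge0$ is the height of its Pl\"ucker point, and $h(W^\perp)=h(W)$. Constant subspaces have height zero. We shall use five facts.

\smallskip\noindent{\bf (S1)} The degree is additive in exact sequences, and a regular bijection $\cE\to\cE'$ gives $\deg\cE\le\deg\cE'$. Hence $\deg(U+U')+\deg(U\cap U')\ge\deg U+\deg U'$.

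\smallskip\noindent{\bf (S2)} For $t\in\mathbb R$ there is a largest subspace $\cE^t\subset\cE$ maximizing $\deg U-t\dim U$. Indeed, this quantity is bounded above, since $\cE$ injects regularly into a sum of copies of a line bundle. Take a maximizing sequence of the largest possible dimension. By {\bf (S1)} the sums of two of its terms are maximizing too, so the sequence is stationary. The $\cE^t$ form the Harder-Narasimhan filtration: the slopes of $\cE^t$ are $\ge t$ and those of $\cE/\cE^t$ are $<t$. A nonzero regular map $\cE\to\cE'$ forces $\mu_{\min}(\cE)\le\mu_{\max}(\cE')$.

\smallskip\noindent{\bf (S3)} One has $\mu_{\max}(\cE\otimes\cE')\le\mu_{\max}(\cE)+\mu_{\max}(\cE')$, and dually for $\mu_{\min}$. For torsion free sheaves on a projective manifold and slopes with respect to a movable class, this is \cite[Theorem~4.2]{GKP}. We apply it on a model where a given subspace of $\cE\otimes\cE'$ is a subbundle, and note that the degree of a subsheaf is at most that of the subspace it defines. The same bound follows for symmetric powers. Also, the slopes of $\bigwedge^\rho\cE$ lie between the sum of the $\rho$ smallest and the sum of the $\rho$ largest slopes of $\cE$.

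\smallskip\noindent{\bf (S4)} Suppose that $\cE$ has slopes $\le0$, that $\phi\colon\cE\to K^m$ is regular and that $\Xi\subset K^m$ is constant. Then $h(\phi(U)+\Xi)\le-\deg U$ for all $U\subset\cE$, by {\bf (S1)}.

\smallskip\noindent{\bf (S5)} If $U'\subset U$ and $U+DU'\subset W\subset K^m$, then $D$ induces a linear map $U/U'\to K^m/W$, which is regular by Lemma~\ref{taut}.

\smallskip
Facts {\bf (S1)}--{\bf (S4)} hold over any subfield of $K$ containing $\kk$.

\subsection{The quantities $\psi_j(t)$}
Let $x^j\in S_j^*$ be the evaluation at a vector of homogeneous coordinates of $x$, and let $\fm_j\subset S_j$ be its kernel. For $t>0$ we set
\[
\psi_j(t)=\min\big\{h(W)+t\dim W\ \colon\ x^j\in W\subset S_j^*\big\}\le j+t.
\]
The minimum is attained when $W/Kx^j=(\fm_j^*)^t$. Contracting with a general linear form and using {\bf (S4)}, we see that $\psi_j(t)$ is nondecreasing in $j$. The forms $(x_\alpha X_\beta-x_\beta X_\alpha)\cdot(\text{monomial})$ span $\fm_j$ and have height at most $1$. So $\fm_j^*$ has slopes $\le1$, and
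\begin{equation}\label{psi1}
\psi_j(1)=j+1.
\end{equation}
The following two properties are proved in Section~\ref{study}.

\begin{proposition}\label{reduction}
Let $0<a<d$ and $l\ge1$ be integers with $H(a)>l(1+a/t)$. If $W\subset S_d^*$ contains $D^s(x^d)$ for $0\le s<l$, then
\[
h(W)+2t\dim W\ge l\,\psi_{d-a}(t).
\]
\end{proposition}

\begin{proposition}\label{structure}
Let $0<t\le1$, suppose that $\Phi:=j-\psi_j(t)\ge100/t$, and put $\theta=64\min(\Phi,\psi_j(t))/\Phi^2$. Then $x$ lies on a $K$-irreducible curve $E$ of degree $e\le5/t$, contained in every constant hyperplane through $x$, such that:
\begin{itemize}
\item[{\bf (i)}] the linear span $\Lambda\subset K^{N+1}$ of $E$ has $\dim\Lambda\le2e$ and $h(\Lambda)\le2\theta$;
\item[{\bf (ii)}] if $(d+1)\theta<1$, then $F$ vanishes on $E$.
\end{itemize}
The same holds over the subfield $\kk(x)$, with $\psi_j$ computed over this subfield.
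\end{proposition}

\subsection{Existence of jet differentials}
Let $\PP=\PP^{r_1-1}\times\PP^{r_2-1}$, with homogeneous coordinates $z_1,\dots,z_r$, where $r=r_1+r_2$. A single projective space corresponds to $r_2=1$. Let $z_i^{(s)}$, $0\le s\le k$, be the jet variables, $z_i^{(s)}$ having weight $s$.

Let $\Psi$ be a bihomogeneous polynomial over $\kk$ of total degree $\delta$, and $\Psi^{(s)}$ its $s$-th total derivative. Fix a nonzero partial derivative, say $\Psi_1=\partial\Psi/\partial z_1$. The conditions $\Psi=\Psi^{(1)}=\dots=\Psi^{(k)}=0$, $\Psi_1\ne0$ define a smooth variety $J_\Psi$. For $k\ge2$ put
\begin{equation}\label{eps}
\sigma=\big\lceil r\log(4\delta rk^4)\big\rceil,\qquad \varepsilon=\frac{\log(41\sigma)}{\log k},\qquad \Delta=k(2+\log k).
\end{equation}

\begin{lemma}\label{siegel}
If $\varepsilon<1$, there is a nonzero polynomial $Q$ over $\kk$ in the $z_i^{(s)}$ such that:
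\begin{itemize}
\item[{\bf (a)}] for each $i$, its degree in $(z_i^{(0)},\dots,z_i^{(k)})$ is at most $\Delta$;
\item[{\bf (b)}] it vanishes to order at least $(1-\varepsilon)\Delta$ along $J_\Psi$;
\item[{\bf (c)}] it defines a section of $\cO(\ell_1,\ell_2)$ on the jet manifold $J_k\PP$, with $\ell_i\le r_i\Delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $q=\ee^{-1/k}$ and $\nu_0=k\log\frac{k}{2\ee\sigma}\ge(1-\varepsilon)\Delta$. Give each monomial in the $z_i^{(s)}$, $1\le s\le k$, a probability proportional to $q^{\rm weight}$. The exponents are then independent geometric variables, that of $z_i^{(s)}$ having mean at most $k/s$.

Call a monomial {\em admissible} if it satisfies {\bf (a)}. Its weight is then at most $rk^3$. The degree in the jets of each $z_i$ has mean at most $k(1+\log k)$. By Markov's inequality, the admissible monomials have probability at least $(2+\log k)^{-r}\ge k^{-r}$.

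Call a monomial {\em bad} if its degree $\beta$ in the jets of $z_1$ is less than $\nu_0$. Markov's inequality for $q^{\sigma\beta}$ bounds the probability of the bad monomials by
\[
q^{-\sigma\nu_0}\prod_{s=1}^k\frac{1-q^s}{1-q^{s+\sigma}}
=q^{-\sigma\nu_0}\prod_{s=1}^\sigma\frac{1-q^s}{1-q^{k+s}}
\le\Big(\ee^{\nu_0/k}\,\frac{2\sigma}k\Big)^{\sigma}=\ee^{-\sigma}.
\]
Since $(3\delta rk^3)^r\ee^{-\sigma}<k^{-r}$, there is a weight $m$ in which the number of admissible monomials exceeds $(2\delta m+1)^r$ times the number of bad ones.

Now take $\Psi^{(s)}$ as a new variable in place of $z_1^{(s)}$, for $1\le s\le k$. By induction on $s$, the product $\Psi_1^{2s-1}z_1^{(s)}$ is a polynomial of weight $s$ in the new variables, whose coefficients are polynomials of degree at most $(2s-1)\delta$ in $z^{(0)}$. If $Q$ is a combination of admissible monomials of weight $m$, the coefficients of $\Psi_1^{2m}Q$ therefore have degree at most $2\delta m$ in $z^{(0)}$. We require the coefficients of the bad monomials in the new variables to vanish identically. There are more unknowns than conditions, so some $Q\ne0$ satisfies {\bf (a)} and {\bf (b)}.

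The polynomials satisfying {\bf (a)} and {\bf (b)} form a finite-dimensional space. It is stable under the connected commutative group of $k$-jets of $\mathbb G_m^2$, which acts by multiplying the two blocks of coordinates. So it contains an eigenvector. Characters of this group factor through $\mathbb G_m^2$, whence {\bf (c)}.
\end{proof}

\section{Differential equations and variation of the hypersurface}

For a polynomial $\Psi$ over $\kk$, let $\dot\Psi$ be obtained by applying $\dd\colon\kk\to\Omega_{\kk/\C}$ to its coefficients. The differentials of the coefficients of $F$ are linearly independent. We identify their span in $\Omega_{\kk/\C}\otimes K$ with $S_d^*$, so that $\dot F(x)=x^d$.

\begin{definition}
A {\em presentation} of $x$ consists of a point $u=(u',u'')\in\PP(K)$, a bihomogeneous polynomial $\Psi$ over $\kk$, and a finite-dimensional subspace $\Xi\subset\Omega_{\kk/\C}$. We require that $\Psi(u)=0$, that some partial derivative $\Psi_\alpha(u)$ be nonzero, and that
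\[
\dot\Psi(u)\in K^\times x^d+\Xi\otimes K.
\]
We put $c=r_1h(u')+r_2h(u'')$ and $b=\dim\Xi$. We denote by $\gamma$ the height of the vector formed by $\dot\Psi(u)$ and the $u_\beta\Psi_\alpha(u)$, with $\alpha,\beta$ in the same block.
\end{definition}

The basic example is $u=x$, $\Psi=F$, $\Xi=0$, where $c=N+1$ and $\gamma\le d$.

\begin{theorem}\label{estimate}
Fix a presentation. Let $0<t\le1$, $0<a<d$ and $k\ge2$ be such that $\varepsilon<1$ in \eqref{eps} and $H(a)>k^2(1+a/t)$. Then
\[
\psi_{d-a}(t)\le c+(\gamma-d)+a+1+2tr+\frac{4b}{k^2}+4\varepsilon\gamma .
\]
\end{theorem}

\subsection{Conormal spaces}
Take $Q$ from Lemma~\ref{siegel}, using a partial derivative which is nonzero at $u$. Choose a smooth affine variety $B$ with $\C(B)\subset\kk$ and with trivial cotangent bundle, over which $F$, $\Psi$, $Q$ and $\Xi$ are defined. By Lemma~\ref{taut}, the $i$-jet of $u$ gives a morphism from a model to $J_i\PP\times B$. Let
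\[
\widetilde\Omega_i=\Omega_i\oplus(\Omega_B\otimes K)
\]
be the pull-back of the cotangent bundle. We have $\Omega_{i-1}\subset\Omega_i$, with quotient $\Omega_0$. Moreover $\Omega_0$ is a subbundle of a trivial bundle, through $\xi\mapsto(u_\beta\xi_\alpha)$. So $\widetilde\Omega_i$ has slopes $\le0$. Set
\[
\cN_i=\ker\big(\widetilde\Omega_i\to\Omega_{K/\C}\big).
\]
This is the conormal space of the Zariski closure over $\C$ of our point of $J_i\PP\times B$. As $\Omega_B\otimes K$ injects into $\Omega_{K/\C}$, the projection $\cN_i\to\Omega_i$ is injective. A nonzero element of $\cN_i$ thus has an {\em order}, the least $s$ such that its projection lies in $\Omega_s$, and a {\em symbol} in $\Omega_s/\Omega_{s-1}=\Omega_0$.

Define $\nabla\colon\widetilde\Omega_i\to\widetilde\Omega_{i+1}$ by the Leibniz rule with respect to $D$, by $\nabla\,\dd y^{(s)}=\dd y^{(s+1)}$ for local coordinates $y$ on $\PP$, and by $\nabla=0$ on $\Omega_B$. It lifts the Lie derivative of $\Omega_{K/\C}$ along $D$, so $\nabla\cN_i\subset\cN_{i+1}$. It raises orders by one, preserves symbols, and satisfies the analogue of {\bf (S5)}.

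Let $\omega\in\cN_0$ be the differential on $\PP\times B$ of a local equation of $\{\Psi=0\}$. Let $\cA_i\subset\cN_i$ be spanned by $\omega,\nabla\omega,\dots,\nabla^i\omega$, and put $\gamma_i=-\deg(\cA_i/\cA_{i-1})$. Each of these lines maps regularly and injectively to the next one by $\nabla$, and to $\Omega_0$ by the symbol. Hence
\[
\gamma=\gamma_0\ge\gamma_1\ge\dots\ge0,\qquad\mu_{\max}(\cA_k)\le-\gamma_k .
\]

\begin{proposition}\label{conormal}
For every $l>k$ there is a subspace $\cN'$ with $\cA_{l-1}\subset\cN'\subset\cN_{l-1}$ and
\[
\deg(\cN'/\cA_{l-1})\ge(l-k)(\gamma_k-c-2\varepsilon\gamma).
\]
\end{proposition}

\begin{proof}
For $\tau>0$ let $\cN_i(\tau)\subset\cN_i$ be the preimage of $(\cN_i/\cA_i)^\tau$. Let $P(\tau)\subset\Omega_0$ be spanned by the symbols of all nonzero elements of $\cN_k(\tau)$, and put
\[
w=\int_0^\infty\big(\dim P(\tau)-1\big)\,\dd\tau .
\]

\smallskip\noindent{\em Step 1: propagation of symbols.}
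Every regular map $\cN_i(\tau)/\cA_i\to\cN_{i+1}/\cN_{i+1}(\tau)$ vanishes by {\bf (S2)}. Applying this first to the inclusion and then to $\nabla$, we get $\cN_i(\tau)+\nabla\cN_i(\tau)\subset\cN_{i+1}(\tau)$. Choose elements of $\cN_k(\tau)$ whose symbols, together with that of $\omega$, form a basis of $P(\tau)$. Their derivatives $\nabla^i$, $0\le i<l-k$, are independent modulo $\cA_{l-1}$, as one sees on the terms of highest order in a relation. Taking for $\cN'/\cA_{l-1}$ the part of $\cN_{l-1}/\cA_{l-1}$ with positive slopes, we obtain
\[
\deg(\cN'/\cA_{l-1})=\int_0^\infty\dim\big(\cN_{l-1}(\tau)/\cA_{l-1}\big)\,\dd\tau\ge(l-k)\,w.
\]
It remains to bound $w$ from below.

\smallskip\noindent{\em Step 2: the leading term of $Q$.}
Let $\nu$ be the multiplicity of $Q$ along the Zariski closure of our point of $J_k\PP\times B$. The Taylor term of degree $\nu$ of $Q$ is a nonzero regular section $Q_\nu$ of $S^\nu\widetilde\Omega_k\otimes\cO(\ell_1,\ell_2)$, and $\deg\cO(\ell_1,\ell_2)\le\Delta c$. Since the point is generic in its closure, $Q_\nu$ is a polynomial in the elements of $\cN_k$. By {\bf (b)}, each of its monomials has at least $(1-\varepsilon)\Delta$ factors in $\cA_k$.

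Filter $\cN_k$ by $\cA_k$, followed by the Harder-Narasimhan filtration of $\cN_k/\cA_k$. Call $\cG_1,\cG_2,\dots$ the graded pieces of the latter, and $\mu_1>\mu_2>\cdots$ their slopes. Give $\cG_i$ the value $\max(\mu_i,0)$, and give $\cA_k$ the value $\mu=\max(\mu_1,0)$, or $0$ if $\cN_k=\cA_k$. The value of a monomial in an adapted basis is the sum of the values of its factors. Let $\ord Q_\nu$ be the least value of a monomial of $Q_\nu$; it does not depend on the adapted basis. An element outside $\cA_k$ can be reduced modulo $\cA_k$ until its symbol is independent of that of $\omega$, so $\mu\le w$. We claim that
\begin{equation}\label{order}
\ord Q_\nu\le\Delta\,(w+\mu).
\end{equation}

Indeed, embed $\cN_k\subset\Omega_k$ in the span of the $\dd z_i^{(s)}$, by lifting the jet to homogeneous coordinates, and extend the filtration by the value $0$. Order the $\dd z_i^{(s)}$ by $s$ first and then by $i$. There is an adapted basis of the form
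\[
\xi_{s,i}=\dd z_i^{(s)}+\text{smaller terms}.
\]
Let $w_i$ be the largest of the values of $\xi_{0,i},\dots,\xi_{k,i}$. If $w_i\ge\tau>0$, then $i$ is the leading index of an element of $P(\tau)$, and there are $\dim P(\tau)$ such indices. Thus $\sum w_i\le w+\mu$. The lexicographically largest monomial of $Q_\nu$ in the $\xi_{s,i}$ has the same exponents as its largest monomial in the $\dd z_i^{(s)}$. By {\bf (a)}, it has at most $\Delta$ factors of each index $i$. This proves \eqref{order}.

\smallskip\noindent{\em Step 3: the slope inequality.}
Order the multidegrees $(\beta_0,\beta_1,\dots)$ with respect to $\cA_k,\cG_1,\dots$ by their value first, and then lexicographically. This filters $S^\nu\cN_k$ by subbundles. The smallest multidegree occurring in $Q_\nu$ gives a nonzero regular section of
\[
S^{\beta_0}\cA_k\otimes S^{\beta_1}\cG_1\otimes S^{\beta_2}\cG_2\otimes\dots\otimes\cO(\ell_1,\ell_2).
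\]
By {\bf (S3)},
\[
0\le-\beta_0\gamma_k+\sum_{i\ge1}\beta_i\mu_i+\Delta c\le-\beta_0(\gamma_k+\mu)+\ord Q_\nu+\Delta c .
\]
Using $\beta_0\ge(1-\varepsilon)\Delta$, \eqref{order} and $\mu\le w$, we find $(1-\varepsilon)\gamma_k\le(1+\varepsilon)w+c$. Hence $w\ge\gamma_k-c-2\varepsilon\gamma$.
\end{proof}

\subsection{Proof of Theorem~\ref{estimate}}
Put $l=k^2$. Let $\phi\colon\widetilde\Omega_{l-1}\to S_d^*$ be the projection to $\Omega_B\otimes K$ followed by a constant retraction. Let $\cA_{l-1}\subset U\subset\cN_{l-1}$. By the definition of a presentation, the space $\phi(U)+\phi(\Xi\otimes K)$ contains $D^s(x^d)$ for $s<l$. Proposition~\ref{reduction} and {\bf (S4)} give
\begin{equation}\label{both}
l\,\psi_{d-a}(t')\le-\deg U+2t'(\dim U+b)\qquad(t\le t'\le1).
\end{equation}
First take $U=\cA_{l-1}$ and $t'=1$. Here $-\deg U\le k\gamma+l\gamma_k$, so \eqref{psi1} yields
\[
\gamma_k\ge d-a-1-\gamma/k-2b/l.
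\]
Next take $U=\cN'$ and $t'=t$. Here $\dim U\le lr$, and Proposition~\ref{conormal} gives
\[
-\deg U\le l(\gamma-\gamma_k+c+2\varepsilon\gamma)+k\gamma .
\]
Insert these bounds in \eqref{both} and use $1/k\le\varepsilon$.\qed

\subsection{Algebraic curves}
When $\overline x$ is a curve, no jets are needed.

\begin{lemma}\label{curve}
Suppose that $\dim\overline x=1$. Take a presentation with $\Xi=0$ and with $u$ nonconstant and defined over $\kk(x)$. Then $\psi_d(t)\le c+tr$, where $\psi_d$ is computed over $\kk(x)$.
\end{lemma}

\begin{proof}
Spread the normalization of $\overline x$ out to a smooth projective family $M\to B$, with a morphism $u\colon M\to\PP$. This is a model. The derivation $D$ gives a nonzero regular section of $T_{M/B}$, so $\deg\Omega_M\le0$. The map $\widetilde\Omega_0\to\Omega_M$ is regular and generically onto, with kernel $\cN_0$. Thus $-\deg\cN_0\le-\deg\widetilde\Omega_0=c$. By {\bf (S4)}, the space $\phi(\cN_0)$ has height at most $c$. It contains $x^d$ and has dimension at most $r$.
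\end{proof}

\section{Algebraic degeneracy and the degree lower bound}

In this section $A$ is a large absolute integer, and $d$ is large in terms of $A$. The constants in $O(\cdot)$ are absolute, and $o(\cdot)$ refers to $d\to\infty$. All of them are effective. We put
\[
\kappa=\big\lceil A^2\sqrt d\,\log d\big\rceil,\qquad N=d-\kappa-1.
\]

\subsection{Growth of the Hilbert function}
If $H$ grows slowly, most coordinates of $x$ are simple rational functions of the others. This yields a presentation which contradicts Theorem~\ref{estimate}.

\begin{lemma}\label{growth}
If $\dim\overline x\ge2$, then $H(J)>\ee^J$ for all integers $1\le J\le\sqrt d/A$.
\end{lemma}

\begin{proof}
Let $J$ be the least integer for which this fails, so that $\ee^{J-1}\le H(J)\le\ee^J$. A general hyperplane section of the $J$-th Veronese image of $\overline x$ is irreducible, nondegenerate and of positive dimension. Its Hilbert function in degree $i$ is therefore at least $i(H(J)-2)+1$. Summing, and using $H(J)\ge3$, we get
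\begin{equation}\label{quadratic}
H(iJ)\ge i^2H(J)/6 .
\end{equation}

Choose general coordinates. Let $V(m,j)\subset K$ be the span over $\kk$ of the monomials of degree $j\le J$ in $x_0,\dots,x_{m-1}$. Its dimension $H(m,j)$ is the largest possible for $m$ linear forms. It is nondecreasing in $m$ and $j$, and lies between $1$ and $\ee^J$. For $1\le m\le AJ^2$ and $0\le j<J$, the numbers
\[
\log\frac{H(m+1,j+1)}{H(m,j+1)}\qquad\text{and}\qquad\log\frac{H(m,j+1)}{H(m,j)}
\]
thus have means at most $1/(AJ)$ and $1$. For some pair $(m,j)$ they are at most $3/(AJ)$ and $3$, and then
\[
H(m+1,j+1)-H(m,j+1)\le\frac{100}{AJ}\,H(m,j).
\]
For each $i\ge m$, the left side bounds the codimension in $V(m,j)$ of the space of all $g$ with $gx_i\in V(m,j+1)$. Divide the indices $m\le i\le N$ into $O(d/(AJ))$ groups of size at most $AJ/200$. In each group, one nonzero $g$ serves for all the indices. With $u=(x_0,\dots,x_{m-1})$ we obtain
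\[
x_i=P_i(u)/G_i(u)\qquad(m\le i\le N).
\]
Here $P_i$ and $G_i$ are forms over $\kk$ of degrees $j+1$ and $j$, each with at most $H(J)$ monomials, and $G_i$ depends only on the group of $i$. The product $\Gamma$ of one denominator for each group has degree $O(d/A)$.

Let $\Xi$ be spanned by the differentials of the coefficients of these forms, so that $b\le2dH(J)$. Put
\[
\Psi=\Gamma^d\,F\big(z_0,\dots,z_{m-1},P_m/G_m,\dots,P_N/G_N\big),
\]
a form of degree $\delta\le d^2$. We have $\Psi(u)=0$ and $\dot\Psi(u)\in\Gamma(u)^dx^d+\Xi\otimes K$. Suppose that all $\Psi_\alpha(u)$ vanish. Differentiating $\Psi(u)=0$ in $\Omega_{K/\C}$ then gives $\dot\Psi(u)=0$. So $x^d\in\Xi\otimes K$ and $H(d)\le b$, contrary to \eqref{quadratic}. We have therefore a presentation, with $c\le m\le d/A$ and $r=m+1$.

The derivative of $P_i/G_i$ at $u$, with respect to a variable or to the coefficients, has the form $(\partial P_i-x_i\,\partial G_i)/G_i$. After division by $\Gamma(u)^{d-1}$, the entries of the vector defining $\gamma$ are thus forms over $\kk$ of degree $d+\deg\Gamma$ in $x$. Hence $\gamma\le d+O(d/A)$.

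Take $t=1$, $a=\lfloor d/10\rfloor$, and the largest $k$ with $k^2(1+a)<H(a)$. By \eqref{quadratic}, $dH(J)/J^2=O(k^2)$. It follows that $b/k^2=O(J^2)$ and that $J+\log d=O(\log k)$. Consequently $\sigma=O(A\log^3k)$ and $\varepsilon=o(1)$, uniformly in $J$. Theorem~\ref{estimate} and \eqref{psi1} now give
\[
d-a+1\le a+O(d/A)+o(d),
\]
which is absurd.
\end{proof}

\subsection{Construction of a curve in the hypersurface}

\begin{proposition}\label{key}
There is a curve $E\subset\{F=0\}$, defined over $K$ and of degree at most $\kappa/3$, all of whose geometric components pass through $x$. It lies in every constant hyperplane through $x$, and its linear span has height less than $1$.
\end{proposition}

\begin{proof}
Put $a=\lfloor\sqrt d/A\rfloor$. We shall use two presentations with $\Xi=0$, $r\le d^2$ and $\delta,\gamma\le2d$. For them, and for $1/d\le t\le1$, we have
\begin{equation}\label{usable}
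\psi_{d-a}(t)\le c+\max(\gamma-d,0)+2tr+O(\kappa/A).
\end{equation}
Indeed, if $\dim\overline x\ge2$, then $H(a)>\ee^a$ by Lemma~\ref{growth}. So Theorem~\ref{estimate} applies with $k=\lfloor\ee^{a/3}\rfloor$, for which $\sigma\le d^3$ and $\varepsilon=O(A\log d/\sqrt d)$. If $\dim\overline x=1$, we work over $\kk(x)$ throughout, and \eqref{usable} follows from Lemma~\ref{curve}.

\smallskip\noindent{\em First presentation.}
Take $u=x$, $\Psi=F$ and $t=\kappa/(10d)$. Since $c=d-\kappa$, inequality \eqref{usable} gives
\[
\Phi=d-a-\psi_{d-a}(t)\ge\kappa/2\ge100/t .
\]
By Proposition~\ref{structure}, $x$ lies in a subspace $\Lambda\subset K^{N+1}$ with
\[
r_1:=\dim\Lambda=O(d/\kappa),\qquad h(\Lambda)=O(1/\kappa).
\]

\smallskip\noindent{\em Second presentation.}
After a permutation of coordinates, $\Lambda$ is the row space of a matrix $(\lambda_0\,\mathrm{Id}\mid\lambda)$ whose nonzero entries are Pl\"ucker coordinates, up to sign. Let $u'$ consist of the first $r_1$ coordinates of $x$, and let $u''=(\lambda_0:\lambda)$. Then $h(u')\le1$ and $h(u'')\le h(\Lambda)$. The point $x$ is the image of $u$ under the bilinear map $\pi(u',u'')=u'\cdot(\lambda_0\,\mathrm{Id}\mid\lambda)$. This map is a submersion at $u$ and $\{F=0\}$ is smooth, so $\Psi=F\circ\pi$ gives a presentation. It satisfies
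\[
r=O(d^2/\kappa),\qquad c=O(d^2/\kappa^2)=o(d),\qquad\gamma\le d\big(1+h(\Lambda)\big)=d+o(d).
\]
With $t=1/\sqrt d$, inequality \eqref{usable} becomes $\psi_{d-a}(t)=o(d)$. Apply Proposition~\ref{structure} again, now with $\Phi\ge d/2$ and $\theta=o(1/d)$. The resulting curve has degree at most $5\sqrt d\le\kappa/3$, and has all the required properties.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
If $C$ is large enough, the hypothesis $d\ge n+C\sqrt n\log n$ implies, for all $n\ge2$, that $d$ is as large as needed above and that $n+1\le N$. View $\PP^{n+1}$ as a coordinate subspace of $\PP^N$. The assertions on $Y$ are in Lemma~\ref{low}.

Suppose that {\bf (ii)} fails for a Zariski dense set of hypersurfaces of $\PP^{n+1}$. We may assume that they all satisfy Lemma~\ref{low}. The forms $\varphi\in S_d$ which restrict to their equations make up a dense set $\mathcal S$. For each of them, choose a map $f_\varphi$ into $\{\varphi=0\}\cap\PP^{n+1}$ which contradicts {\bf (ii)}, the puncture being placed at infinity. We are in the situation of Subsection~\ref{heights}, and the curve of Proposition~\ref{key} lies in $\PP^{n+1}$.

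Consider the pairs $(p,\varphi)$ such that $p$ lies on a curve in $\PP^{n+1}$ of degree at most $\kappa/3$ on which $\varphi$ vanishes. They form a closed subset of $\PP^{n+1}\times S_d$. Its equations vanish at $(x,F)$, hence at $(f_\varphi,\varphi)$ for some $\varphi\in\mathcal S$. Since $\kappa\le d-n-2$, Lemma~\ref{low} shows that the image of $f_\varphi$ lies in $Y$, a contradiction.

Finally, if $f$ is a nonconstant entire curve, then $f\circ\exp$ does not extend to infinity. So {\bf (i)} follows from {\bf (ii)}.\qed

\section{Study of the quantities $\psi_j(t)$}\label{study}

We now prove the two propositions which were admitted above.

\subsection{Proof of Proposition~\ref{reduction}}
Let $O_i^j\subset S_j^*$ be spanned by the $D^s(x^j)$ with $s<i$. By {\bf (S5)}, each nonzero quotient $O^j_{i+1}/O^j_i$ is a regular image of $Kx^j$, so $h(O_i^j)\le ij$. Define $U_i\subset S_a^*$ and $W_i\subset S_d^*$ by
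\[
U_i/O_i^a=(S_a^*/O_i^a)^t,\qquad W_i/O_i^d=(S_d^*/O_i^d)^{2t}.
\]
Then $U_0=W_0=0$, and $W_i\subset W_{i+1}$ by {\bf (S2)}. The space $W_l$ minimizes $h+2t\dim$ among the subspaces containing $O_l^d$. It is thus enough to prove, for $0\le i<l$ and $\cG=W_{i+1}/W_i$, that
\begin{equation}\label{increment}
-\deg\cG+2t\dim\cG\ge\psi_{d-a}(t).
\end{equation}

We first show that $D^i(x^a)\notin U_i$. Otherwise $D$ induces a regular map $U_i/O_i^a\to S_a^*/U_i$, which vanishes by {\bf (S2)}. Then $U_i$ is stable under $D$ and contains all the derivatives of $x^a$. The Wronskian criterion gives $\dim U_i\ge H(a)$. On the other hand $t\dim U_i\le h(O_i^a)+ti\le l(a+t)$, against the hypothesis.

Let $\cB=U_i^\perp\subset S_a$. Its slopes are $>-t$. By the Leibniz rule, $O_i^d$ annihilates $\cB\cdot S_{d-a}$. So does $W_i$, because the map $(W_i/O_i^d)\otimes S_{d-a}\to\cB^*$ vanishes by {\bf (S2)}. Contraction therefore gives a regular map
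\[
\cG\otimes\cB\longrightarrow S_{d-a}^*,\qquad D^i(x^d)\otimes G\longmapsto\langle D^i(x^a),G\rangle\,x^{d-a}.
\]
For general $G\in\cB$, the image of $\cG$ contains $x^{d-a}$. Let $\rho$ be its dimension. Taking minors, we get a nonzero regular map
\[
\textstyle\bigwedge^\rho\cG\otimes S^\rho\cB\longrightarrow Kx^{d-a}\otimes\bigwedge^{\rho-1}\fm_{d-a}^*\subset\bigwedge^\rho S^*_{d-a}.
\]
The slopes of $\cG$ are $<2t$. By {\bf (S3)}, those of the source are at least
\[
\deg\cG-2t(\dim\cG-\rho)-\rho t,
\]
and those of the target are at most
\[
-(d-a)+(\rho-1)t+\max_{U\subset\fm_{d-a}^*}(\deg U-t\dim U)=\rho t-\psi_{d-a}(t).
\]
Comparing the two bounds gives \eqref{increment}.\qed

\subsection{Proof of Proposition~\ref{structure}}
The proof does not use $D$, so it is also valid over $\kk(x)$. General linear forms will be taken with complex coefficients.

Define $W_i\subset S_i^*$ by $W_i/Kx^i=(\fm_i^*)^t$, and let $I_i=W_i^\perp$. The slopes of $I_i$ are $>-t$ and those of $\fm_i/I_i$ are $\le-t$. So $I_i$ contains the image of every regular map to $\fm_i$ from a bundle with slopes $>-t$. In particular $I=\bigoplus I_i$ is an ideal, and it contains the constant linear forms vanishing at $x$. The quotient ring $\mathsf R$ satisfies $\dim\mathsf R_i=\dim W_i\le1+i/t$.

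\smallskip\noindent{\em Step 1: the ideal defines a curve.}
Let $\ell$ be a general linear form and $\rho_i=\dim(\mathsf R/\ell\mathsf R)_i$. If $\rho_{i+1}=0$ with $i<j$, then $\mathsf R_j=\ell^{j-i}\mathsf R_i$. Contraction with $\ell^{j-i}$ then embeds $W_j/Kx^j$ regularly in $\fm_i^*$, whence $\Phi\le\deg(W_j/Kx^j)\le i$. Thus $\rho_i>0$ for $i\le\Phi$.

We use the following cases of the theorems of Green, Macaulay and Gotzmann on graded quotients of a polynomial ring \cite[4.2.12, 4.2.10, 4.3.3]{BH}. If the piece of degree $i$ has dimension at most $\sum_{\alpha=0}^{e_0-1}(i+1-\alpha)$, with $e_0\le i$, then modulo a general linear form it has dimension at most $e_0$. If it has dimension at most $i$, the next piece is not larger. If moreover these two dimensions are equal and the ideal is generated in degree $i$, the Hilbert function is constant from degree $i$ on.

Take $e_0=\lceil4/t\rceil\le\Phi/20$. For $i\ge\Phi/4$ we have $\dim\mathsf R_i\le e_0i/2$, so the $\rho_i$ are at most $e_0$ and do not increase. Hence there is an $i$ with
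\[
\Phi/4\le i\le\Phi-1,\qquad\rho_{i+1}=\rho_i>0.
\]
Fix this $i$. Modulo $\ell$, the ideal generated by $I_i$ has Hilbert function $\rho_i$ in degrees $i$ and $i+1$, and therefore in all higher degrees. So the zero set of $I_i$ meets a general hyperplane in at least one and at most $e_0$ points. Let $E$ be a one-dimensional component over $K$. Its degree $e$ is at most $e_0\le5/t$, and it lies in the constant hyperplanes through $x$.

\smallskip\noindent{\em Step 2: plane projections.}
Consider a general projection to $\PP^2$. Let $y$ be the image of $x$, and $G$ the equation of the image of $E$, which has degree $e$. Let $I'$ be the ideal attached to $y$ as $I$ was to $x$. Then $I'\subset I$, so $I'_i=G\cdot I''$ for a space $I''$ of ternary forms. As a bundle, $I'_i=KG\otimes I''$. Since $h(y)\le1$,
\[
\dim I''\ge\binom{i+2}2-1-\frac it\ge\frac{i^2}4 .
\]
The slopes of $I''$ are $>-t$. If $G(y)\ne0$, then $I''$ vanishes at $y$, so $I''\subset I'_{i-e}$. Its multiples of degree $i$ would all lie in $G\cdot I''$, which is too small. Hence $G(y)=0$. The projection being general, $x\in E$.

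By {\bf (S4)}, the function $\psi_i$ of $y$ is at most that of $x$. Therefore
\[
\frac{i^2}4\,h(G)\le h(I'_i)\le\psi_i(t)\le\min\big(\Phi,\psi_j(t)\big),
\]
and $h(G)\le\theta$.

\smallskip\noindent{\em Step 3: all projections at once.}
Choose $X_0,X_1$ general, so that $(X_0:X_1)$ is finite of degree $e$ on $E$ and $x_0\ne0$. Let $\tau$ be an indeterminate, and let $y_1,\dots,y_e$ be the points of $E$ with $X_0=1$, $X_1=\tau$. For a variable linear form $\xi$, put
\[
\mathsf G(\xi,\tau,T)=\prod_{\alpha=1}^e\big(T-\xi(y_\alpha)\big)\in K[\xi,\tau,T].
\]
For general complex $\xi$ this is the equation $G_\xi$ of a projection as in Step~2.

Let $m_0$ be the dimension of the space of polynomials of degree $\le e$ in $\xi$. Take $m>m_0$ general values of $\xi$. Any $m_0$ of them determine $\mathsf G$ by interpolation. So at each prime divisor $v$ of a suitable model, $1\le\|G_\xi\|_v\le\|\mathsf G\|_v$, with equality on the right for all but at most $m_0$ of these values. By \eqref{product}, $(m-m_0)h(\mathsf G)\le m\theta$. Letting $m\to\infty$, we obtain $h(\mathsf G)\le\theta$.

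\smallskip\noindent{\em Step 4: conclusion.}
Extend $v$ to rational functions of $\tau$ by the Gauss norm, and then in any way to algebraic functions. Gauss's lemma gives
\[
\prod_\alpha\|y_\alpha\|_v=\|\mathsf G\|_v,\qquad\|y_\alpha\|_v\ge1 .
\]
At a complex value of $\tau$, the product is at most $\|\mathsf G\|_v$.

The $2e$ points over two general complex values of $\tau$ span $\Lambda$, by B\'ezout's theorem. The exterior product of a basis chosen among them is $\eta\,p$, where $p$ is a Pl\"ucker vector of $\Lambda$ over $K$ and $\eta\ne0$ is algebraic. For every extension of $v$ we have $|\eta|_v\|p\|_v\le\|\mathsf G\|_v^2$. Taking the norm of $\eta$ and summing as in \eqref{product}, we get $h(\Lambda)\le2\theta$. This is {\bf (i)}.

Suppose that $F$ does not vanish on $E$. Then $\prod_\alpha F(y_\alpha)\in K[\tau]$ is nonzero, of height at most $d\theta$. It is divisible by $x_0\tau-x_1$, so $h(x_0:x_1)\le d\theta$ by Gauss's lemma. Moreover $\mathsf G$ is monic in $T$, has total degree $e$ in $(\tau,T)$, and vanishes at $\tau=x_1/x_0$, $T=\xi(x)/x_0$. Thus
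\[
\|x\|_v\le\|\mathsf G\|_v\max\big(|x_0|_v,|x_1|_v\big).
\]
Summing gives $1=h(x)\le(d+1)\theta$. This proves {\bf (ii)}, and completes the proof of Theorem~\ref{main}.\qed

\section{The Kobayashi pseudodistance when $2d\ge3n+2$}

We prove Theorem~\ref{lines}. If $X$ contains no line, then $Y$ is empty, and we conclude by Brody's theorem \cite{Brody}: a compact complex space without nonconstant entire curves is Kobayashi hyperbolic. This applies when $d\ge2n$. Suppose from now on that $X$ contains lines.

\subsection{The lines}
Plane conics, including the singular and nonreduced ones, depend on $3n+2$ parameters and impose $2d+1$ conditions. So $X$ contains none. Its lines $L$ are therefore disjoint, and $N_{L/X}$ has no summand $\cO(1)$, which would give a plane double line. As $X$ is generic, $H^1(N_{L/X})=0$ for all $L$ \cite[V.4.3]{Kol}. Hence $N_{L/X}$ is a sum of copies of $\cO$ and $\cO(-1)$. It follows that the variety $\mathcal F$ of lines is smooth, that the universal line embeds onto $Y$, and that $N_{Y/X}|_L$ is a sum of copies of $\cO(-1)$.

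We claim that for generic $X$, there is no nonconstant entire curve in $\mathcal F$. Otherwise such curves exist for a dense set of equations. Intersect each of these moving lines with a general hyperplane, and compose with $\exp$. After extending the equations to $\PP^N$ as before, we are in the situation of Subsection~\ref{heights}, and $x$ is the intersection of a line of the hypersurface with a constant hyperplane. By Lemma~\ref{low} and the disjointness of lines, this line is the curve $E$ of Proposition~\ref{key}. The coordinates of $x$ are constant linear combinations of its Pl\"ucker coordinates. So $h(x)<1$, a contradiction.

By Theorem~\ref{main}, a nonconstant entire curve lies in $Y$. Its projection to $\mathcal F$ is constant, so it lies in a line.

\subsection{Contraction}
Blow up $Y$ in $X$. The exceptional divisor is fibered over $\mathcal F$ in products of two projective spaces, on which its conormal bundle is $\cO(1,1)$. Fujiki's criterion \cite[Theorem~2]{Fuj} allows one to blow down a divisor along a proper map, provided that the conormal bundle is relatively ample and that the first higher direct images of its positive powers vanish. Both conditions hold here, and the blowing down factors through $X$. We obtain a holomorphic map $\varpi\colon X\to X'$ onto a compact complex space, which is an isomorphism outside $Y$ and restricts to $Y\to\mathcal F$.

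An entire curve in $X'$ either lies in $\mathcal F$ or lifts to $X$. In both cases it is constant, so $X'$ is hyperbolic by Brody's theorem. Holomorphic maps do not increase the Kobayashi pseudodistance. Two points of $X$ at pseudodistance zero thus have the same image under $\varpi$, that is, they coincide or lie on a line of $X$. The converse is clear.\qed

\medskip
The table compares the known bounds for hypersurfaces of dimension $n$.

\begin{center}
\begin{tabular}{llll}
\hline
\rule{0pt}{12pt} & {\bf degree} & {\bf set of equations} & {\bf the set $Y$}\\
\hline
\rule{0pt}{14pt}\cite{DMR} & $2^{n^5}$ & Zariski open & proper\\
\cite{BK} & $16n^3(5n+4)$ & Zariski open & proper\\
\cite{GHX1} & $2n$, for large $n$ & full measure & empty\\
Theorem~\ref{main} & $n+C\sqrt n\log n$ & Zariski open & rational normal curves\\
\hline
\end{tabular}
\end{center}

\end{document}
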